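\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathcal M}
\newcommand{\Z}{\mathbb Z}

\title{New estimates for the sphere problem and for the mean value of class numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the number of lattice points in a three-dimensional ball of radius $R$, centred at the origin, differs from the volume by $O(R^{1.2921})$. The previous exponent was $55/42=1.3095\ldots$. We obtain the corresponding improvement of Gauss's formula for the mean value of class numbers. The proof combines a new mean square estimate for exponential sums at Farey fractions with the recent zero-free half-plane for Dirichlet $L$-functions. Without the latter we obtain $O(R^{1.2993})$.
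\end{abstract}

\section{Introduction}
The sphere problem asks for the order of the error made when the number of lattice points in a ball is replaced by its volume. It is closely tied to the mean value of the class numbers of definite binary quadratic forms. We lower the exponent in both problems. The conjectured exponents remain open.

\subsection{The sphere problem and class numbers}
\begin{definition}
For $R\geq1$, let
$$\Delta(R)=\#\{\mathbf x\in\Z^3:\ |\mathbf x|\leq R\}-\frac43\pi R^3 .$$
\end{definition}
It is conjectured that $\Delta(R)=O(R^{1+\varepsilon})$. The record exponents since 1963, each up to $\varepsilon$, are the following.
\begin{center}
\begin{tabular}{ll}
J.-R. Chen \cite{Ch}, I. M. Vinogradov \cite{Vi} & $4/3=1.3333\ldots$\\
F. Chamizo and H. Iwaniec \cite{CI1} & $29/22=1.3181\ldots$\\
D. R. Heath-Brown \cite{HB2} & $21/16=1.3125$\\
C. Bellotti and B. Kerr \cite{BK} & $55/42=1.3095\ldots$
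\end{tabular}
\end{center}

Let $h(-n)$ be the number of classes of primitive positive definite forms of discriminant $-n$, with $h(-n)=0$ for $n\equiv1,2\pmod 4$. Write
$$\sum_{n\leq X}h(-n)=\frac{\pi}{18\zeta(3)}X^{3/2}-\frac{3}{2\pi^2}X+E(X).$$
Chamizo and Iwaniec \cite{CI2} proved $E(X)=O(X^{29/44+\varepsilon})$. B. Jia, C. Luo, X. Song and W. Xiong \cite{JLSX} recently reached the exponent $55/84=0.6547\ldots$.

The two problems are linked by the Hurwitz class number $\HH(n)$. It counts all classes of discriminant $-n$, primitive or not, with weights $1/2$ and $1/3$ for the multiples of $x^2+y^2$ and $x^2+xy+y^2$. By a theorem of Gauss, the number of representations of $n\geq1$ as a sum of three squares is
\begin{equation}\label{gauss}
r_3(n)=12\big(\HH(4n)-2\HH(n)\big).
\end{equation}

\subsection{Main result}
\begin{theorem}\label{main}
Let $\theta=2447/8379=0.29203\ldots$. For every $\varepsilon>0$ we have
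\begin{equation}\label{claim}
\Delta(R)=O(R^{1+\theta+\varepsilon}),\qquad E(X)=O(X^{(1+\theta)/2+\varepsilon}).
\end{equation}
In particular, $\Delta(R)=O(R^{1.2921})$ and $E(X)=O(X^{0.6461})$.
\end{theorem}
The proof uses the following result from a recent preprint.
\begin{theorem}[OpenAI \cite{OA}]\label{qrh}
No Dirichlet $L$-function has a zero with $\operatorname{Re}s>7/8$.
\end{theorem}

\noindent\textit{Remark.} L. Alp\"oge \cite{Al} has announced a formalized proof of the Riemann Hypothesis for Dirichlet $L$-functions. We do not use it. It would imply the Lindel\"of Hypothesis, which leads to smaller exponents; see the remark at the end of Section 5.

\subsection{Outline of the proof and further results}
Theorem \ref{qrh} enters at one point only. Without it we have the following result.
\begin{theorem}\label{second}
The estimates \eqref{claim} hold with $\theta=6445/21537=0.29925\ldots$, independently of Theorem \ref{qrh}.
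\end{theorem}

The idea of combining character sums with exponential sums in this problem is due to Chamizo and Iwaniec \cite{CI1}. They use exponential sums for a smoothed count and character sums to remove the smoothing. In Section 2 we cut the whole error term into pieces $T(K,M)$, where $K$ is the length of an interval of discriminants and $M$ is the size of the moduli. Both methods apply to every piece.

Section 3 treats large $M$ by character sums. The quadratic large sieve was brought into the problem by Heath-Brown \cite{HB2}. The Weyl bound for real characters and Bourgain's exponent pair are used by Bellotti and Kerr \cite{BK}.

In Section 4 we bound $T(K,M)$ by the mean square of an exponential sum over fractions $r/b$. We then apply differencing and Poisson summation, and merge two variables into their product, as in \cite{Ch,Vi,CI1}. The new step is to enlarge the set of fractions to all $r/(bp)$ and to average over $p$. This shrinks the diagonal in the last application of Cauchy's inequality, and gives Proposition \ref{key}. It is similar in spirit to Iwaniec's averaging over the level \cite{Iw}. The estimates are combined in Section 5.

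\smallskip
\noindent\textit{Notation.} We write $e(x)=e^{2\pi ix}$ and $\widehat f(\xi)=\int f(x)e(-\xi x)\,dx$. The indicator function of the squares is denoted by $\square$. We fix a small $\varepsilon>0$ and assume that $X=R^2$ is large. The relation $U\lesssim V$ means $|U|\ll_\varepsilon R^{C\varepsilon}V$ with an absolute constant $C$. A quantity is negligible if it is $O_B(R^{-B})$ for every $B$.

\section{Decomposing the error term}
For $q\geq1$ and $n\in\Z$, let
$$\rho_q(n)=\#\{b\bmod 2q:\ b^2\equiv-n\ (\mathrm{mod}\ 4q)\},\qquad
\lambda_q(n)=\sum_{dm=q}\ell(d)\rho_m(n),$$
where $\ell$ is the Liouville function. Expansions in the $\lambda_q$ are also used in the study of the prime geodesic theorem, see \cite{SY}.

\begin{lemma}[Zagier {\cite[Proposition 3]{Za}}]\label{zagier}
Let $n\geq1$ and $L_n(s)=\sum_q\lambda_q(n)q^{-s}$. Then $L_n=0$ for $n\equiv1,2\pmod4$. If $-n=Df^2$ with a fundamental discriminant $D$, then
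$$L_n(s)=B_n(s)L(s,\chi_D),\qquad B_n(s)=\sum_{d\mid f}\mu(d)\chi_D(d)d^{-s}\sigma_{1-2s}(f/d).$$
The function $\Lambda_n(s)=(n/\pi)^{s/2}\Gamma(\frac{s+1}2)L_n(s)$ is entire, $\Lambda_n(s)=\Lambda_n(1-s)$, and $\Lambda_n(1)=\sqrt\pi\,\HH(n)$.
\end{lemma}
The last identity is the class number formula. If $B_n(s)=\sum_d\beta_n(d)d^{-s}$, the divisor bound gives
\begin{equation}\label{beta}
\sum_d|\beta_n(d)|d^{-1/2}\ll n^\varepsilon,\qquad\text{and hence}\qquad\sum_{q\leq Q}|\lambda_q(n)|\ll n^\varepsilon Q .
\end{equation}
By the functional equation,
$\Lambda_n(1)=\frac1{2\pi i}\int_{(2)}\Lambda_n(s)\big(\frac1{s-1}+\frac1s\big)ds$. Therefore
\begin{equation}\label{afe}
\HH(n)=\sum_{q\geq1}\lambda_q(n)\,U(\sqrt n/q),
\end{equation}
where
$$U(y)=\frac1{2\pi i}\int_{(2)}u(s)y^s\,ds,\qquad u(s)=\pi^{-(s+1)/2}\,\Gamma\Big(\frac{s+1}2\Big)\frac{2s-1}{s(s-1)} .$$
Moving the contour shows that $y^rU^{(r)}(y)\ll_{r,B}\min(y,y^B)$ for $r\geq0$ and $B\geq1$. In particular $\HH(n)\ll n^{1/2+2\varepsilon}$.

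From now on $j\in\{1,2\}$ is fixed.

\begin{lemma}\label{fourier}
We have
$$1_{j\mid n}\,\lambda_q(n)=\sum_{a\bmod4q}\gamma(a,q)\,e\Big(\frac{an}{4q}\Big),\qquad
\gamma(a,q)=\frac{\square((a,q))}{8q}\sum_{\substack{b\bmod 4q\\ j\mid b}}e\Big(\frac{ab^2}{4q}\Big).$$
For $a\geq1$ the function $c_a(q)=q^{1/2}\gamma(a,q)$ has period $4a$, and
$$c_a(q)\ll\square((a,q))\,(a,q)^{1/2}.$$
\end{lemma}
\begin{proof}
The congruence $b^2\equiv-n\pmod{4m}$ forces $b\equiv n\pmod 2$. Thus
$$1_{j\mid n}\,\rho_m(n)=\sum_{c\bmod4m}e\Big(\frac{cn}{4m}\Big)\cdot\frac1{8m}\sum_{\substack{b\bmod4m\\ j\mid b}}e\Big(\frac{cb^2}{4m}\Big).$$
The last factor depends only on the fraction $c/4m$. Putting $q=dm$, $a=dc$ and using $\sum_{d\mid g}\ell(d)=\square(g)$, we obtain the expansion.

Let $G(a,m)=\sum_{b\bmod m}e(ab^2/m)$. The sum over $b$ in $\gamma(a,q)$ equals $G(a,4q)$ if $j=1$ and $2G(a,q)$ if $j=2$. The remaining assertions follow from $|G(a,m)|^2\leq2m(a,m)$ and the Landsberg--Schaar relation
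\[m^{-1/2}G(a,m)=e(1/8)(2a)^{-1/2}\sum_{b\bmod2a}e\Big(-\frac{mb^2}{4a}\Big).\qedhere\]
\end{proof}

Fix a real even Schwartz function $\eta$ with $\widehat\eta=1$ on $[-1,1]$ and $\widehat\eta=0$ outside $[-2,2]$. Put
$$\phi(t)=\int_t^\infty\eta(x)\,dx,\qquad\psi(t)=\phi(t)-\phi(t/2).$$
Then $\psi$ is a Schwartz function, and $\widehat\psi(\xi)=(\widehat\eta(2\xi)-\widehat\eta(\xi))/(2\pi i\xi)$ is supported in $1/2\leq|\xi|\leq2$.

\begin{definition}
Let $1\leq K\leq R^{1+\varepsilon}$ and $1/2\leq M\leq R^{1+\varepsilon}$. Let $V$ be a real smooth function supported in $[1,4]$, with $V^{(r)}\ll_r1$. We set
$$T=T(K,M)=\frac1M\sum_qV\Big(\frac qM\Big)\sum_{\substack{n\in\Z\\ j\mid n}}\lambda_q(n)\,\psi\Big(\frac{n-X}K\Big),$$
and $A=M/K$, $N=X/K^2$.
\end{definition}
Note that $1\lesssim N$ and $A^2\lesssim N$.

\begin{proposition}\label{reduction}
Let $0<\theta<1/2$. If for every small $\varepsilon>0$ we have $T\lesssim R^\theta$ for all $j,K,M,V$, then \eqref{claim} holds.
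\end{proposition}
\begin{proof}
Define
$$E_j(X)=\sum_{\substack{1\leq n\leq X\\ j\mid n}}\HH(n)-\frac1j\Big(\frac\pi{18}X^{3/2}-\frac X4\Big),\qquad
S(K)=\sum_{\substack{n\geq1\\ j\mid n}}\HH(n)\,\phi\Big(\frac{n-X}K\Big).$$
By \eqref{gauss}, $\Delta(R)=12E_2(4X)-24E_1(X)+1$. By M\"obius inversion,
$$E(X)=\sum_{f\leq R}\mu(f)E_1(X/f^2)+O(R).$$
It is therefore enough to prove $E_j(X)\lesssim R^{1+\theta}$. The sum in $E_j(X)$ differs from $S(1)$ by $\lesssim R$. Let $K_0$ be the largest power of $2$ not exceeding $R^{1+\varepsilon}$.

\smallskip
\noindent\textit{\textbf{Step 1.} The sum $S(K_0)$.}
Let $F_q(t)=U(\sqrt t/q)\phi((t-X)/K_0)$ for $t>0$, and $F_q(t)=0$ otherwise. This is a Schwartz function. By \eqref{afe}, Lemma \ref{fourier} and Poisson summation,
$$S(K_0)=\sum_{q\geq1}\sum_{a\in\Z}\gamma(a,q)\widehat F_q\Big(-\frac a{4q}\Big).$$
For $r\geq2$, the bounds for $U$ give
$$\|F_q^{(r)}\|_1\ll_r q^{2-2r}+RK_0^{1-r}(1+q/R)^{-r-2}.$$
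Here the first term arises when all derivatives fall on $U$. Since $|\gamma(a,q)|\leq1/2$, the terms with $a\neq0$ contribute $\ll\sum_qq^r\|F_q^{(r)}\|_1\ll1$ if $r$ is large in terms of $\varepsilon$.

We have $\gamma(0,q)=\square(q)/(2j)$. The terms with $a=0$ thus give
$$\frac1j\int_0^\infty m(t)\,\phi\Big(\frac{t-X}{K_0}\Big)dt,\qquad m(t)=\frac1{4\pi i}\int_{(2)}u(s)\zeta(2s)t^{s/2}\,ds .$$
We move the contour to $\operatorname{Re}s=-1$. As $u(1/2)=\zeta(-2)=0$, the only poles are $s=1$ and $s=0$, and
$$m(t)=\frac\pi{12}\sqrt t-\frac14+O(t^{-1/2}).$$
The function $\phi-1_{(-\infty,0]}$ is odd away from $0$ and decays rapidly. Hence
$$S(K_0)=\frac1j\Big(\frac\pi{18}X^{3/2}-\frac X4\Big)+O\Big(R+\frac{K_0^2}R\Big).$$

\noindent\textit{\textbf{Step 2.} The differences.}
For $K<K_0$ we have
$$S(K)-S(2K)=\sum_{n\geq1,\ j\mid n}\HH(n)\,\psi\Big(\frac{n-X}K\Big).$$
We insert \eqref{afe}. The terms with $|n-X|>KR^\varepsilon$ or $q>R^{1+\varepsilon}$ are negligible. In the others,
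$$U(\sqrt n/q)-U(R/q)\ll\frac{|n-X|}{Rq}.$$
By \eqref{beta}, replacing $U(\sqrt n/q)$ with $U(R/q)$ costs $\lesssim K^2/R\lesssim R$. A smooth dyadic partition gives $U(R/q)=\sum_M(R/M)V_M(q/M)$ with admissible weights $V_M$. Thus $S(K)-S(2K)\lesssim R+R\max|T|$. Summing over $K=1,2,4,\ldots,K_0/2$ finishes the proof.
\end{proof}

\section{Estimates for $T(K,M)$ by character sums}
We need two known results. The first is the Weyl bound of Conrey and Iwaniec, in the general form proved by Petrow and Young \cite{PY}: for a primitive character $\chi$ of conductor $d$,
\begin{equation}\label{weyl}
L(1/2+it,\chi)\ll\big(d(1+|t|)\big)^{1/6+\varepsilon}.
\end{equation}
The second is Heath-Brown's large sieve \cite[Corollary 2]{HB1}: if $\chi$ runs over the real primitive characters of conductor at most $Q$, then
\begin{equation}\label{qls}
\sum_\chi\Big|\sum_{m\leq Y}a_m\chi(m)\Big|^2\ll(QY)^\varepsilon(Q+Y)\sum_{m_1,m_2\leq Y}\square(m_1m_2)|a_{m_1}a_{m_2}| .
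\end{equation}

\begin{proposition}\label{char}
The following estimates hold. Only (c) depends on Theorem \ref{qrh}.\\
(a) $T\lesssim K$.\\
(b) $T\lesssim KM^{-1/2}R^{1/3}$.\\
(c) $T\lesssim KM^{-1/8}$.\\
(d) If $K\leq R^{1/2}$ and $M\geq R^{2/3}$, then $T\lesssim K^{5/6}$.
\end{proposition}
\begin{proof}
We may restrict to $|n-X|\leq KR^\varepsilon$ and $n\equiv0,3\pmod4$. Part (a) follows from \eqref{beta}. Let $\widetilde V$ be the Mellin transform of $V$. It decays rapidly on vertical lines, and
\begin{equation}\label{mellin}
\sum_q\lambda_q(n)V\Big(\frac qM\Big)=\frac1{2\pi i}\int_{(\sigma)}\widetilde V(s)M^sB_n(s)L(s,\chi_D)\,ds .
\end{equation}
For $\sigma\geq1/2$ we have $B_n(s)\lesssim1$. Taking $\sigma=1/2$ and using \eqref{weyl} gives (b).

Theorem \ref{qrh} implies $L(s,\chi_D)\ll(|D|(1+|t|))^\varepsilon$ on the line $\sigma=7/8+\varepsilon$. This is Littlewood's argument with the Borel--Carath\'eodory and three circles theorems (cf. \cite[\S14.2]{Ti}). Part (c) follows.

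For (d), take $\sigma=1/2$. Because of the support of $V$, we may replace $L(s,\chi_D)$ in \eqref{mellin} by $L^*(s,\chi_D)=\sum_{m\leq4M}\chi_D(m)m^{-s}$. If $n<n'$ have the same $D$, then $\sqrt{n'}-\sqrt n\geq1$. So the integers $n$ under consideration have distinct $D$. Applying \eqref{qls} to the cube of $L^*$, we get
$$\sum_{|D|\leq2X}|L^*(1/2+it,\chi_D)|^6\lesssim X+M^3\ll M^3 .$$
H\"older's inequality now gives $T\lesssim M^{-1/2}K^{5/6}M^{1/2}$.
\end{proof}

\section{Mean square of an exponential sum at Farey fractions}
Put $Z=X/8$. Let $g(y)=\widehat\psi(-1/(8y))$ for $y>0$, and $g(y)=0$ otherwise. Then $g$ is smooth and supported in $[1/16,1/4]$.

\begin{definition}
For a real number $\beta$ and an integer $b\geq1$, let
$$f(x)=g\Big(\frac xK\Big)e\Big(\frac Zx+\beta x\Big),\qquad W(\alpha)=\sum_{v\in\Z}f(\alpha+2v),\qquad
\MM(b)=\sum_{r\bmod2b}\Big|W\Big(\frac rb\Big)\Big|^2 .$$
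\end{definition}
All estimates below are uniform in $\beta$.

\begin{lemma}\label{farey}
We have $T=0$ unless $A\geq1/32$. Moreover,
\begin{align}
T&\ll\frac K{M^{3/2}}\sup_\beta\sum_{2A\leq a\leq32A}\ \sum_{r\bmod4a}\square((a,r))(a,r)^{1/2}\Big|W\Big(\frac r{2a}\Big)\Big|,\label{first}\\
T^2&\lesssim\frac1M\sup_\beta\sum_{4A\leq b\leq64A}\MM(b).\label{square}
\end{align}
\end{lemma}
\begin{proof}
Lemma \ref{fourier} and Poisson summation in $n$ give
$$T=\frac{2K}{M^{3/2}}\operatorname{Re}\sum_{a\geq1}\sum_qc_a(q)V_1\Big(\frac qM\Big)\widehat\psi\Big(-\frac{aK}{4q}\Big)e\Big(\frac{aX}{4q}\Big),$$
where $V_1(y)=y^{-1/2}V(y)$. Only $2A\leq a\leq32A$ occur. With $x=q/(2a)$, the last two factors equal $g(x/K)e(Z/x)$. By Fourier inversion,
$$V_1(2ax/M)=\int v_a(\tau)e(\tau x/K)\,d\tau,\qquad v_a(\tau)\ll(1+\tau^2)^{-1}.$$
Splitting $q$ into classes modulo $4a$ proves \eqref{first}. Since $\sum_a\sum_r(a,r)\lesssim A^2$, Cauchy's inequality gives \eqref{square}.
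\end{proof}

For $h\in\Z$ and real $y$ we set
$$I_h(y)=\int g\Big(\frac{x-h}K\Big)\overline{g\Big(\frac{x+h}K\Big)}\,e\Big(\frac{2Zh}{x^2-h^2}+xy\Big)dx .$$

\begin{proposition}\label{ls}
We have $T\lesssim M^{1/2}$ and $T\lesssim R(KM)^{-1/2}$.
\end{proposition}
\begin{proof}
The first bound follows from \eqref{square} and $W\ll K$.

Integration by parts gives $I_h(0)\ll K(1+N|h|)^{-2}$, so that
$$\int_0^2|W(\alpha)|^2d\alpha\leq\sum_h|I_h(0)|\lesssim K .$$
The function $W'-2\pi i\beta W$ is $N$ times a sum of the same shape as $W$, in which $g$ is replaced by another weight with bounded derivatives. The integral of its squared modulus is therefore $\lesssim N^2K$. Let $\alpha$ run over a subset of $[0,2)$ with gaps $\gg B^{-2}$, where $1\ll B\ll A$. Gallagher's inequality \cite[Chapter 1]{Mo}, applied to $e(-\beta\alpha)W(\alpha)$, gives
$$\sum_\alpha|W(\alpha)|^2\lesssim(B^2+N)K\lesssim NK,\qquad\text{whence}\qquad\sum_\alpha|W(\alpha)|\lesssim B(NK)^{1/2}.$$

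In \eqref{first}, collect the terms in which $r/a$ has reduced denominator in $[B,2B)$. Then $(a,r)=d^2$ with $d\asymp(A/B)^{1/2}$. Each fraction occurs for $O((A/B)^{1/2})$ values of $d$, each time with weight $d$. Its total weight is thus $O(A/B)$. Summing over dyadic $B$ we find
\[T\lesssim KM^{-3/2}A(NK)^{1/2}=R(KM)^{-1/2}.\qedhere\]
\end{proof}

We use exponent pairs $(k,l)$ in the following form \cite[Chapter 3]{GK}. Fix $\sigma<1$, $\sigma\neq0$. Suppose that $\Theta(t)=G\cdot(t^\sigma+\vartheta(t))$ for $t\asymp1$, where $G\neq0$ is real and a fixed number of derivatives of $\vartheta$ are sufficiently small. Then, for $Q\gg1$ and any interval of integers $w\asymp Q$,
\begin{equation}\label{pair}
\sum_we(\Theta(w/Q))\ll(|G|/Q)^kQ^l+Q/|G| .
\end{equation}

Let $H$ be an integer with $1\leq H\leq K$. We apply the Weyl--van der Corput inequality to $W(r/b)$ and sum over $r$. This gives
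\begin{equation}\label{vdc}
\MM(b)\ll\frac KH\sum_{|h|<H}\Big(1-\frac{|h|}H\Big)C_h(b),\qquad C_h(b)=\sum_{x\in b^{-1}\Z}f(x-h)\overline{f(x+h)} .
\end{equation}
Trivially $C_h(b)\ll bK$, and $C_{-h}(b)=\overline{C_h(b)}$. In the next two propositions we may replace $H$ by its integer part.

\begin{proposition}\label{simple}
Let $(k,l)$ be an exponent pair and $1\leq H\leq KR^{-\varepsilon}$. Then
$$T^2\lesssim M/H+(NH)^kM^{l-k}.$$
\end{proposition}
\begin{proof}
For $b\asymp A$, the sum $C_h(b)$ runs over integers $bx\asymp M$. Up to a constant, its phase is $2Zh/(x^2-h^2)$. For $1\leq h<H$, partial summation and \eqref{pair} with $\sigma=-2$ give
$$C_h(b)\ll(Nh)^kM^{l-k}+M/(Nh).$$
We insert this into \eqref{vdc} and \eqref{square}.
\end{proof}

The principal estimate of the paper is the following.

\begin{proposition}\label{key}
Let $(k,l)$ be an exponent pair, $1\leq H\leq KR^{-\varepsilon}$ and $1\leq P\leq R$. Then
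$$T^4\lesssim\frac{M^2P^2}{H^2}+\frac NP+(NH)^l(KP)^{1+k-l}+N^{1/2}H^{3/2}P+(NP)^{2/3}H .$$
\end{proposition}
\begin{proof}
\textit{\textbf{Step 1.} Enlarging the denominators.}
Every fraction with denominator $b$ can be written with denominator $bp$. Hence $\MM(b)\leq\MM(bp)$ for every integer $p\geq1$. We average over all integers $p\in[P,2P]$. By \eqref{square} and \eqref{vdc},
\begin{equation}\label{amp}
T^2\lesssim\frac1{AHP}\sup_\beta\sum_{b\asymp A}\sum_p\sum_{|h|<H}\Big(1-\frac{|h|}H\Big)C_h(bp).
\end{equation}
There are $\lesssim1$ values of $h$ with $N|h|\leq R^\varepsilon$. They contribute $\lesssim MP/H$, which accounts for the first term of the proposition.

It remains to bound the contribution $\Omega$ to \eqref{amp} of a range $H_1\leq h<2H_1$, where $1\leq H_1\leq H$ and
$$F:=NH_1\gg R^\varepsilon .$$
By Poisson summation, $C_h(bp)=e(-2\beta h)\,bp\sum_{u\in\Z}I_h(pbu)$.

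\smallskip
\noindent\textit{\textbf{Step 2.} Stationary phase.}
After the substitution $x=Kt$, the phase of $I_h(y)$ becomes
$$F\Big(\frac{h/H_1}{4(t^2-h^2/K^2)}+\frac{Ky}F\,t\Big).$$
Unless $y$ is positive and $y\asymp F/K$, repeated integration by parts gives $I_h(y)\ll_BK(F+K|y|)^{-B}$. Such terms are negligible. Put
$$Q=\frac F{KP},\qquad w=bu .$$
We may restrict to $w\asymp Q$, and assume $Q\gg1$. Each $w$ arises from $\lesssim1$ pairs $(b,u)$, so
$$\Omega\lesssim\frac1H\sum_{w\asymp Q}\Big|\sum_{h,p}c_{h,p}I_h(pw)\Big|+1,$$
with bounded coefficients $c_{h,p}$ independent of $w$.

For $y\asymp F/K$ there is a single stationary point with $t\asymp1$, and the second derivative there is $\asymp F$. The stationary phase formula \cite[\S7.7]{Ho} gives
$$I_h(y)=KF^{-1/2}\omega_h(Ky/F)\,e(\Phi_h(y))+O(KF^{-3/2}).$$
Here $\omega_h$ and $\omega_h'$ are bounded, and $\Phi_h(y)$ is the critical value of the phase. Substituting $x=(4Zh/y)^{1/3}t$, we find
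\begin{equation}\label{phi}
\Phi_h(y)=(4Zhy^2)^{1/3}\,\Psi\Big(\big(h^2y/(4Z)\big)^{2/3}\Big),
\end{equation}
where $\Psi(z)$ is the critical value of $t+\frac1{2(t^2-z)}$ near $t=1$. The function $\Psi$ is analytic near $0$, with
$$\Psi(z)=\sum_{r\geq0}\Psi_rz^r,\qquad\Psi_0=\frac32,\qquad\Psi_1=\frac12 .$$

The error term contributes $\lesssim F^{-1/2}\ll1$ to $\Omega$. We apply Cauchy's inequality in $w$ and remove the weights $\omega_h$ by partial summation. Since $K^2Q/F=K/P$, we obtain
\begin{equation}\label{omega}
|\Omega|^2\lesssim1+\frac K{H^2P}\sum_{h,p,h',p'}S(h,p,h',p').
\end{equation}
Here $S=S(h,p,h',p')$ is the maximum of
$$\Big|\sum_{w\in J}e\big(\Phi_h(pw)-\Phi_{h'}(p'w)\big)\Big|$$
over the subintervals $J$ of the range $w\asymp Q$.

By the divisor bound, $\lesssim H_1P$ quadruples satisfy $hp^2=h'p'^2$. For them we use $S\ll Q$. Their contribution to \eqref{omega} is $\lesssim KH_1Q/H^2\leq N/P$.

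\smallskip
\noindent\textit{\textbf{Step 3.} If $hp^2\neq h'p'^2$, then}
\begin{equation}\label{S}
S\lesssim(KP)^kQ^l+F^{1/2}H/K+Q(P^2/N)^{1/3}.
\end{equation}
Put $t=w/Q$ and $\delta=(H_1/K)^2\leq R^{-2\varepsilon}$. By \eqref{phi}, $\Phi_h(pw)=\xi t^{2/3}\Psi(zt^{2/3})$, where
$$\xi=(4Zhp^2Q^2)^{1/3}\asymp F,\qquad z=\big(h^2pQ/(4Z)\big)^{2/3}\asymp\delta .$$
Define $\xi',z'$ in the same way from $h',p'$. The phase of $S$ is
$$\Theta(t)=\sum_{r\geq0}\Psi_rd_r\,t^{2(r+1)/3},\qquad d_r=\xi z^r-\xi'z'^r .$$
Let $G=|d_0|+|d_1|$. Since $hp^2$ and $h'p'^2$ are distinct integers of order $H_1P^2$, we have
\begin{equation}\label{size}
N/P^2\ll|d_0|\leq G\ll F,\qquad d_1\ll\delta F .
\end{equation}
The recurrence $d_{r+2}=(z+z')d_{r+1}-zz'd_r$ gives $|d_r|\leq(C\delta)^{r-1}G$ for $r\geq1$, with a constant $C$. Thus
\begin{equation}\label{theta}
\Theta(t)=\tfrac32d_0t^{2/3}+\tfrac12d_1t^{4/3}+O(\delta G),
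\end{equation}
and this relation may be differentiated any fixed number of times. If $G\leq1$, then \eqref{S} follows from $S\ll Q$ and \eqref{size}. So let $G>1$, and let $c>0$ be a sufficiently small constant.

\textit{Case 1:} $|d_1|\leq c|d_0|$. Then \eqref{pair} applies with $\sigma=2/3$, and
$$S\ll(F/Q)^kQ^l+Q/G\ll(KP)^kQ^l+QG^{-1/3}.$$
By \eqref{size}, this implies \eqref{S}.

\textit{Case 2:} $|d_1|>c|d_0|$. Then $G\ll\delta F$. The matrix formed by the second and third derivatives of $t^{2/3}$ and $t^{4/3}$ is invertible for $t>0$. Hence \eqref{theta} gives $|\Theta''|+|\Theta'''|\asymp G$ and $\Theta^{(4)}\ll G$. The range of $t$ therefore splits into $O(1)$ intervals, on each of which $|\Theta''|\asymp G$ or $|\Theta'''|\asymp G$.

We use the second derivative test \cite[Theorem 2.2]{GK}: a sum over an interval of length $Y$, whose phase has second derivative of order $\Lambda$, is $O(Y\Lambda^{1/2}+\Lambda^{-1/2}+1)$. An interval of the first kind contributes $O(G^{1/2}+QG^{-1/2})$.

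On an interval of the second kind, $\Theta''$ is monotonic, and the set where $|\Theta''|\leq\tau G$ has length $O(\tau)$. We estimate trivially where $|\Theta''|\leq G^{2/3}$, at a cost of $O(QG^{-1/3}+1)$. The part where $|\Theta''|\asymp\tau G$, with $G^{-1/3}\leq\tau\ll1$, contributes
$$O\big(\tau^{3/2}G^{1/2}+Q(\tau G)^{-1/2}+1\big).$$
Summing over dyadic $\tau$ gives $S\lesssim G^{1/2}+QG^{-1/3}$. Since $G^{1/2}\ll F^{1/2}H/K$, we again obtain \eqref{S}.

\smallskip
\noindent\textit{\textbf{Step 4.} Conclusion.}
There are $O(H^2P^2)$ quadruples. By \eqref{S}, those with $hp^2\neq h'p'^2$ contribute to \eqref{omega}
$$\lesssim F^l(KP)^{1+k-l}+F^{1/2}HP+FP^{2/3}N^{-1/3}.$$
As $F\leq NH$, this is bounded by the last three terms of the proposition. These also absorb the term $1$ in \eqref{omega}.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{second}}
By Proposition \ref{reduction} it suffices to show that $T\lesssim R^\theta$. Write
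$$K=R^\kappa,\qquad M=R^\mu,\qquad N=R^\nu,\qquad\nu=2-2\kappa .$$
Bourgain \cite[Theorem 6]{Bo} proved that $(13/84+\varepsilon,55/84+\varepsilon)$ is an exponent pair. Applying van der Corput's $A$-process twice and then the $B$-process, we obtain, up to $\varepsilon$, the pair
$$(k,l)=\Big(\frac{76}{207},\frac{110}{207}\Big),\qquad\text{with}\quad1+k-l=\frac{173}{207}.$$

Suppose that $2\theta\leq\mu\leq\mu_0$. In Proposition \ref{key} we choose $P=R^{p_0}$ and $H=R^{h_0}$, where
$$p_0=\max(0,\nu-4\theta),\qquad h_0=\mu_0+p_0-2\theta .$$
The first two terms are then at most $R^{4\theta}$. The other three have the exponents
\begin{gather*}
t_3=\frac{110}{207}(\nu+h_0)+\frac{173}{207}(\kappa+p_0),\\
t_4=\frac\nu2+\frac{3h_0}2+p_0,\qquad t_5=\frac23(\nu+p_0)+h_0 .
\end{gather*}
Thus $T\lesssim R^\theta$ provided that
\begin{equation}\label{check}
h_0\leq\kappa-\varepsilon\qquad\text{and}\qquad\max(t_3,t_4,t_5)\leq4\theta .
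\end{equation}
In both proofs $\mu_0$ is a continuous piecewise linear function of $\kappa$. It is therefore enough to verify \eqref{check} at the end points and at the break points of $\mu_0$ and $p_0$. The entries in the tables are rounded to four decimals.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\theta=2447/8379$, so that $4\theta=1.16815\ldots$. Propositions \ref{char}(b), (c) and \ref{ls} give $T\lesssim R^\theta$ unless
$$2\theta\leq\mu\leq\mu_0:=\min\Big(8(\kappa-\theta),\ 2\kappa+\frac23-2\theta,\ 2-\kappa-2\theta\Big).$$
These inequalities force $5\theta/4\leq\kappa\leq2-4\theta$. We find:
$$\begin{array}{l|ccccc}
\kappa&p_0&h_0&t_3&t_4&t_5\\ \hline
5\theta/4\approx0.3650&0.1017&0.1017&1.1190&0.8893&1.0162\\
\theta+1/9\approx0.4032&0.0255&0.3303&4\theta&1.1179&1.1432\\
1-2\theta\approx0.4159&0&0.3303&1.1439&1.0796&1.1091\\
4/9\approx0.4444&0&0.3874&1.1678&1.1367&1.1281\\
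2-4\theta\approx0.8318&0&0&0.8739&0.1682&0.2242
\end{array}$$
The equality in the second row is
$$110\Big(\frac{40}9-10\theta\Big)+173\Big(\frac{17}9-5\theta\Big)=828\,\theta,$$
which determines $\theta$. Hence \eqref{check} holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
Let $\theta=6445/21537$, so that $4\theta=1.19700\ldots$. For $\kappa\leq\theta$ we use Proposition \ref{char}(a).

Let $\theta<\kappa\leq6\theta/5$. If $\mu\geq2/3$, we use Proposition \ref{char}(d). If $\mu<2/3$, we use Proposition \ref{simple} with the pair $(1/6,2/3)$ and $H=R^{1/14}$. Since $\nu<1.402$, it gives
$$T^2\lesssim R^{0.596}+R^{0.579}\ll R^{2\theta}.$$

Finally let $\kappa\geq6\theta/5$. By Propositions \ref{char}(b) and \ref{ls} we may assume that
$$2\theta\leq\mu\leq\mu_0:=\min\Big(2\kappa+\frac23-2\theta,\ 2-\kappa-2\theta\Big),$$
and hence that $\kappa\leq2-4\theta$. We find:
$$\begin{array}{l|ccccc}
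\kappa&p_0&h_0&t_3&t_4&t_5\\ \hline
6\theta/5\approx0.3591&0.0848&0.2726&4\theta&1.1347&1.1837\\
1-2\theta\approx0.4015&0&0.2726&1.1165&1.0075&1.0707\\
4/9\approx0.4444&0&0.3585&1.1524&1.0934&1.0993\\
2-4\theta\approx0.8030&0&0&0.8805&0.1970&0.2627
\end{array}$$
The equality in the first row is
$$110\Big(\frac{14}3-\frac{52}5\theta\Big)+173\Big(2-\frac{26}5\theta\Big)=828\,\theta .$$
Hence \eqref{check} holds. Proposition \ref{char}(c) has not been used.
\end{proof}

\noindent\textit{Remark.} Under the Lindel\"of Hypothesis for real characters, \eqref{mellin} gives $T\lesssim KM^{-1/2}$. Then $T\lesssim R^{1/4}$ unless $R^{1/2}<M<K^2R^{-1/2}$. In that range, Proposition \ref{simple} with the pair $(1/2,1/2)$ and $H=MR^{-1/2}$ gives the same bound. So on this hypothesis \eqref{claim} holds with $\theta=1/4$. We have not optimized this value and do not claim it as new.

\end{document}
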